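# K-theory of Weighted and Smooth Crossed Products by Coarsely Embeddable Groups

Claude

*Autonomous unpublished manuscript*

**Contents**

Introduction
1. Crossed Products by Locally Compact Groups
 - 1.1 Definitions and Preliminaries
 - 1.2 Passing to Probability Measures is Injective
 - 1.3 The Assembly Map is an Isomorphism
 - 1.4 Replacing Banach Algebras with Fréchet Algebras
2. Crossed Products by Discrete Groups
3. Examples and Applications

## Abstract

We extend the Thom isomorphism for smooth and $L^1$ crossed products to an assembly isomorphism for every second countable locally compact group that embeds coarsely into Hilbert space. The coefficients may be Banach or Fréchet algebras, and the action need not be isometric. We deduce the Bost conjecture for these groups. We also deduce the Baum–Connes conjecture for the countable ones with the rapid decay property, including mapping class groups.

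## Introduction

Phillips and Schweitzer [PS] carried Connes's Thom isomorphism [Co] and the Pimsner–Voiculescu sequence over to smooth crossed products of Fréchet algebras by $\mathbb R$ and $\mathbb Z$, for actions of polynomial growth. They did the same for $L^1$ crossed products by isometric actions. Their theorems can be read as saying that an assembly map is an isomorphism for these two groups. We prove the following.

**Main Theorem.** *Let $G$ be a second countable locally compact group which embeds coarsely into Hilbert space. For every unconditional completion $\mathcal A(G)$ and every coefficient Banach algebra $A$, the assembly map with values in $K_*(\mathcal A(G,A))$ is an isomorphism. The same holds for the representable K-theory of rapidly decaying crossed products of Fréchet algebras, with respect to any weight.*

The terms are defined in §1.1 and §1.4. The completion may be $L^1(G)$ or any weighted $L^1$ algebra, and every strongly continuous action on a Banach algebra can be accommodated. The theorem has these consequences.

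- The Thom isomorphism holds for all contractible Lie groups and all weights. In particular it holds under the stronger decay conditions left aside in [PS].
- The Bost conjecture, with coefficients, holds for all countable exact groups. These include all countable linear groups, mapping class groups and $\mathrm{Out}(F_n)$.
- The Baum–Connes conjecture holds for every countable coarsely embeddable group with property RD. In particular it holds for mapping class groups and their subgroups.

Bost's Oka principle [Bo] handles exponential weights for isometric actions of abelian groups. Thom and Pimsner–Voiculescu theorems for bornological algebras are in [CMR]. The closest earlier result is Lafforgue's [La2]. He proved the isomorphism for all unconditional completions, with C\*-algebra coefficients, for a-T-menable groups and for groups acting properly on suitable nonpositively curved or strongly bolic spaces. His class contains hyperbolic groups [MY] and some relatively hyperbolic groups [LD]. It is not known to be contained in ours. Colimits were treated in [BEL], and Paravicini [Pa] proved split surjectivity for proper Banach algebra coefficients. For general coarsely embeddable groups the Baum–Connes assembly map was known to be injective [Hi, STY, DL]. To our knowledge the surjectivity of Lafforgue's map was open, even for $\ell^1(G)$ with $G$ exact.

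We start from Higson's device [Hi] of replacing $A$ by $C(\Omega,A)$, where $\Omega$ is a space of probability measures. Tu's theorem [Tu] settles the problem over $\Omega$. The new step is Theorem 1.2.6: for *every* $G$, this replacement is injective on the K-theory of the crossed product.

The natural final statement would be the Main Theorem for all groups. We have neither proved nor disproved it; see Remark 3.4.

In §1.1 we define the crossed products and the assembly map. Section 1.2 contains the injectivity theorem, and §1.3 and §1.4 deduce the Main Theorem. In §2 we enlarge the class of discrete groups by extensions and colimits, and §3 contains applications.

Throughout, $G$ is second countable and locally compact, with left Haar measure and a continuous proper length function $\ell$. Actions are strongly continuous, and $G$-C\*-algebras are separable. A *weight* is a continuous submultiplicative function $G\to[1,\infty)$. The symbols $\odot$ and $\hat\otimes$ denote the algebraic and completed projective tensor products, and $\otimes$ between C\*-algebras is the minimal one. We write $A^+$ for the unitization.

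## §1 Crossed Products by Locally Compact Groups

We first describe the idea behind §1.2. Let $\Omega$ be a compact convex $G$-space. It may have no invariant probability measure, so $\mathbb C\to C(\Omega)$ need not split equivariantly. A substitute for a splitting is the index of the de Rham complex of $\Omega$, twisted by an idempotent. This resembles the transfers in work on the Farrell–Jones conjecture, such as [BLR]. The difficulty is that $\Omega$ is infinite dimensional.

We cut the complex off at degree $n$, ending with the closed $n$-forms. The Poincaré homotopy on $(n+1)$-forms has norm $O(1/n)$. For the usual norm, wedging with a 1-form can have norm of order $n$, and nothing is gained. Lemma 1.2.1 gives a norm for which the wedge has norm $O(\sqrt n)$. The closed $n$-forms are then a module over functions, up to an error $O(n^{-1/2})$.

Once $n$ is fixed, we choose a norm on tangent vectors which makes $\Omega$ compact and which $G$ distorts very slowly. This makes the truncated complex Fredholm. Banach representations of small exponential growth are Lafforgue's tool [La2], and rescaling directions to gain compactness goes back to Higson and Kasparov [HK].

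### §1.1 Definitions and Preliminaries

**1.1.1 Definition** [La2]. An *unconditional completion* $\mathcal A(G)$ is the completion of the convolution algebra $C_c(G)$ in a submultiplicative norm such that $|\phi|\le|\psi|$ implies $\|\phi\|_{\mathcal A}\le\|\psi\|_{\mathcal A}$.

**1.1.2 Definition.** A *coefficient algebra* is a Banach algebra $A$ with an action $\alpha$ of $G$ and a family of equivalent norms $\|\cdot\|_g$, $g\in G$, such that for some continuous function $w$,
$$\|a\,\alpha_g(b)\|_{gs}\le\|a\|_g\|b\|_s,\qquad \|\alpha_g(b)\|_{gs}\le w(g)\|b\|_s,\qquad \|a\|_{gs}\le\|a\|_g\,w(s).$$
The equivalence of the norms is then uniform on compact subsets of $G$. A *morphism* is an equivariant homomorphism which is bounded for these norms, uniformly in $g$.

The *crossed product* $\mathcal A(G,A)$ is the completion of $C_c(G,A)$, with product $(f*f')(g)=\int f(s)\alpha_s(f'(s^{-1}g))\,ds$, in the submultiplicative norm
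$$\|f\|=\inf\{\|\phi\|_{\mathcal A} : \phi\in C_c(G),\ \|f(g)\|_g\le\phi(g)\text{ for all }g\}.$$

This norm is continuous for the inductive limit topology. For each compact $Y\subseteq G$ we also have
$$\int_Y\|f(g)\|\,dg\le C_Y\|f\|. \tag{1}$$
Indeed, fix a nonzero $\chi_0\in C_c(G)$ with $0\le\chi_0\le1$. Choose $\chi\ge0$ in $C_c(G)$ equal to $1$ on $Y^{-1}\operatorname{supp}\chi_0$. Then $\phi*\chi\ge(\int_Y\phi)\chi_0$ for all $\phi\ge0$.

If $D$ is a $G$-C\*-algebra, then $D\hat\otimes A$ is a coefficient algebra for the diagonal action and the projective norms. If $\Omega$ is a compact $G$-space, then $C(\Omega,A)$ is one for the supremum norms.

**1.1.3 Example.** For an isometric action we may take $\|a\|_g=\|a\|$, which gives Lafforgue's crossed product. For a general action, let $u,v$ be weights with $\|\alpha_g\|\le v(g)$. Put
$$\|a\|_g=u(g)\sup\{\|a\,\alpha_g(b)\|: b\in A^+,\ \|b\|\le1\}.$$
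Apart from the factor $u(g)$, this is the norm of the operator $b\mapsto a\alpha_g(b)$. So Definition 1.1.2 holds with $w=uv$, and
$$u(g)\|a\|\le\|a\|_g\le u(g)v(g)\|a\|. \tag{2}$$
A weight $v$ always exists: convolve $\max(1,\|\alpha_g\|)$ with a bump function and multiply by a large constant.

**1.1.4 Facts from Kasparov theory.** We use the following results.

1. [Th, Me] A homotopy invariant, split exact, stable functor from $G$-C\*-algebras to abelian groups factors through $KK^G$. Here *stable* means that it inverts the maps $D\otimes\mathcal K(\mathcal H)\to D\otimes\mathcal K(\mathcal H\oplus\mathcal H')$, for nonzero separable $G$-Hilbert spaces.
2. [MN, §§4, 9] There is an exact triangle $\Sigma N\to P\to\mathbb C\to N$ in $KK^G$, unique up to isomorphism, with two properties. First, $N$ is zero in $KK^H$ for every compact subgroup $H$. Second, $P$ lies in the localizing subcategory generated by the algebras $C_0(G/H)$ with $H$ compact.
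3. [MN, §§4, 5, 7] If $D$ is proper, then $N\otimes D$ is zero in $KK^G$. For every $D$, the algebra $P\otimes D$ lies in the localizing subcategory generated by the proper algebras, and $K^{\rm top}_*(G;N\otimes D)=0$. The functor $K_*^{\rm top}(G;-)$ is homological and preserves countable direct sums.

**1.1.5 Lemma.** *Fix $\mathcal A(G)$ and a coefficient algebra $A$. Then*
$$F_*(D)=K_*\bigl(\mathcal A(G,D\hat\otimes A)\bigr)$$
*defines a homological functor on $KK^G$ which preserves countable direct sums.*

*Proof.* A homotopy of equivariant \*-homomorphisms induces a bounded, pointwise continuous path of homomorphisms of crossed products. So $F_*$ is homotopy invariant.

An extension with a bounded linear section gives an extension of crossed products, since the section can be applied pointwise. The resulting six term sequences give split exactness, exactness for mapping cones, and $F_1(D)\cong F_0(\Sigma D)$.

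The crossed product for a countable direct sum is the closure of the union of those for the finite partial sums. So $F_*$ preserves such sums, by continuity of K-theory.

For stability, let $U$ be the representation of $G$ on $\mathcal H$. Multiplying $f(g)$ on the right by $U_g$ is an isometric isomorphism onto the crossed product for the trivial action on $\mathcal H$. It is compatible with $\mathcal H\subseteq\mathcal H\oplus\mathcal H'$. For the trivial action, the crossed product is the closure of an increasing union of matrix algebras over $\mathcal A(G,D\hat\otimes A)$. This proves stability, and 1.1.4(1) applies. ∎

**1.1.6 Definition.** Following [MN], the *assembly map* is the map $F_*(P)\to F_*(\mathbb C)=K_*(\mathcal A(G,A))$. It is an isomorphism exactly when $F_*(N)=0$.

For C\*-algebra coefficients we compare this with Lafforgue's map in Corollary 1.3.5. We do not use the $KK^{\rm ban}$ formulation of [Pa].

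The next lemma is a form of Green's imprimitivity theorem, and computes $F_*$ on the building blocks of $P$. For a compact group $H$, let $K^H_*(A)$ be the direct limit of the groups $K_*((\operatorname{End}V\odot A)^H)$ over the finite dimensional unitary representations $V$ of $H$.

**1.1.7 Lemma.** *For each compact subgroup $H$ there is a natural isomorphism $F_*(C_0(G/H))\cong K^H_*(A)$.*

*Proof.* Let $B=\mathcal A(G,C_0(G/H)\hat\otimes A)$. Associate to a compactly supported $f\in B$ the kernel
$$k_f(x,y)=\alpha_x^{-1}\bigl(f(xy^{-1})(xH)\bigr),\qquad x,y\in G.$$
Convolution becomes composition of kernels with respect to right Haar measure, which we use for the rest of this proof. Also $k_f(xs,ys)=\alpha_s^{-1}(k_f(x,y))$ for $s\in H$. The $H$-invariant scalar kernels in $C_c(G\times G)$ act as bounded multipliers on $B$.

Choose finite dimensional subspaces $V_1\subseteq V_2\subseteq\cdots$ of $C_c(G)$, invariant under right translation by $H$, whose union is dense in the inductive limit topology. Let $p_j$ be the kernel of the orthogonal projection onto $V_j$. An approximate identity argument shows that $\bigcup p_jBp_j$ is dense in $B$. Hence $K_*(B)=\varinjlim K_*(p_jBp_j)$.

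Let $A'$ be the Fréchet algebra of those $a\in A$ whose orbit map $x\mapsto\alpha_x(a)$ lies in $C(Y)\hat\otimes A$ for every compact $Y\subseteq G$. It contains every element $\int\psi(x)\alpha_x^{-1}(a)\,dx$ with $\psi\in C_c(G)$, because the orbit map of that element is the Bochner integral $\int\psi(x\,\cdot)\otimes\alpha_x^{-1}(a)\,dx$.

Let $(\xi_i)$ be an orthonormal basis of $V_j$. The kernel of $p_jfp_j$ is $\sum\xi_i(x)a_{il}\overline{\xi_l(y)}$, where
$$a_{il}=\iint\overline{\xi_i(x)}\,k_f(x,y)\,\xi_l(y)\,dx\,dy.$$
When $f$ is an elementary tensor, $a_{il}$ is an element of the kind just described. Together with (1), this shows that $f\mapsto a_{il}$ is continuous from $B$ to $A'$. Conversely, an invariant matrix $(a_{il})$ over $A'$ comes from the element
$$f(g)(xH)=\sum\xi_i(x)\overline{\xi_l(g^{-1}x)}\,\alpha_x(a_{il}),$$
which depends continuously on the matrix. Thus $p_jBp_j\cong(\operatorname{End}V_j\odot A')^H$.

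This algebra is dense in $(\operatorname{End}V_j\odot A)^H$, as one sees by smoothing the entries and averaging over $H$. It is also spectrally invariant there, by the Bochner–Phillips principle: a pointwise invertible element of $C(Y)\hat\otimes M_r(A^+)$ is invertible. (A Neumann series inverts it near each point of $Y$, and a partition of unity joins the local inverses.) So the two algebras have the same K-theory [Bo, Theorem A.2.1].

Finally, every irreducible representation of $H$ occurs in some $V_j$. Multiplicities do not affect the limit. Indeed, if $V\subseteq V'\subseteq V^r$, then the algebra for $V'$ lies between the algebra for $V$ and the $r\times r$ matrices over it, and the two have the same K-theory. ∎

Taking $G=H$ gives $K_*^H(A)\cong K_*(L^1(H,A))$. When $H$ is trivial we may take $V_1$ one dimensional. The isomorphism is then induced by natural homomorphisms
$$B\longleftarrow p_1Bp_1\longrightarrow A. \tag{3}$$

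### §1.2 Passing to Probability Measures is Injective

In this subsection $G$ is arbitrary, $Z$ is a nonempty compact metrizable $G$-space, and $\Omega$ is the compact convex $G$-space of probability measures on $Z$.

**1.2.1 Lemma.** *Let $W$ be a real normed space. For a bounded alternating $k$-linear form $\xi:W^k\to\mathbb C$, put*
$$\|\xi\|=\sup\ 2^{k-m}\Bigl(\sum_{i_1<\dots<i_k}|\xi(v_{i_1},\dots,v_{i_k})|^2\Bigr)^{1/2},$$
*the supremum being over all $m\ge k$ and all $v_1,\dots,v_m$ in the unit ball. This is a norm, equal to the dual norm when $k=1$. For a bounded operator $T$ on $W$, a vector $v$ and a 1-form $\lambda$,*
$$\|T^*\xi\|\le\|T\|^k\|\xi\|,\qquad \|\iota_v\xi\|\le\|v\|\,\|\xi\|,\qquad \|\lambda\wedge\xi\|\le3\sqrt{k+1}\,\|\lambda\|\,\|\xi\|.$$

*Proof.* Let $M$ be the supremum of the terms with $m=k$. Since $\binom mk\le2^m$, a general term is at most $2^{k-m/2}M$. So the supremum is finite and may be restricted to $m\le2k$. The statement about $k=1$ follows.

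The first inequality is clear. For the second, let $\|v\|=1$ and adjoin $v$ to $v_1,\dots,v_m$. The sum for $\iota_v\xi$ is part of the sum for $\xi$, and the factors $2^{(k-1)-m}$ and $2^{k-(m+1)}$ agree.

For the third we may assume $m\le2k+2$. Pull the forms back along the map $\mathbb R^m\to W$ given by $v_1,\dots,v_m$. The square root in the definition becomes the Hilbert norm on $\Lambda\mathbb C^m$. On that Hilbert space, wedging with a vector has operator norm equal to the length of the vector. Here the length is at most $\sqrt m\,\|\lambda\|$. So the term for $\lambda\wedge\xi$ is at most $2\sqrt m\,\|\lambda\|\|\xi\|$, and $2\sqrt{2k+2}\le3\sqrt{k+1}$. ∎

For $\phi\in C_c(G,\mathbb R)$ and $f\in C(Z,\mathbb R)$, write $\phi*f=\int\phi(g)\,gf\,dg$.

**1.2.2 Lemma.** *Let $c>1$, and let $S_0$ be a finite subset of the unit ball of $C(Z,\mathbb R)$. There is a compact absolutely convex subset $S$ of the unit ball, containing $S_0$ and with dense span, which has the following properties. Let $V$ be the span of the functions $\phi*f$ with $f\in S$.*

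1. *$gS\subseteq c^{\ell(g)}S$ for all $g\in G$.*
2. *For each $\eta>0$ there are distinct points $z_j\in Z$ and a finite partition of unity $\chi_j\in V$ such that the operator $\pi f=\sum f(z_j)\chi_j$ satisfies $\pi S\subseteq c^2S$ and $\|\pi f-f\|_\infty\le\eta$ for $f\in S$.*

*Proof.* Using finer and finer partitions of unity, choose operators $\pi_if=\sum_jf(z_{ij})\chi_{ij}$ which converge strongly to the identity. Enlarge $S_0$ to a compact subset $S_1$ of the unit ball by adding $0$ and a null sequence containing a nonzero multiple of each $\chi_{ij}$. The sets
$$\mathcal T=\{c^{-\ell(g)}g:g\in G\}\cup\{0\},\qquad\mathcal U=\{c^{-1}\pi_i:i\in\mathbb N\}\cup\{c^{-1}\mathrm{id}\}$$
consist of contractions and are strongly compact. Hence $\mathcal T(\mathcal U\mathcal T)^rS_1$ is compact, and it lies in the ball of radius $c^{-r}$. The union of these sets over $r\ge0$ is therefore totally bounded. Let $S$ be its closed absolutely convex hull.

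Subadditivity of $\ell$ gives (1). Also $\pi_iS\subseteq cS$. For (2), put $\pi f=\phi*\pi_if$, where $\phi\ge0$ has integral $1$ and is supported in $\{\ell\le1\}$. Since $S$ is compact, the approximation holds when $i$ is large and the support of $\phi$ is close to the identity. ∎

Fix such a set $S$. Let $W$ be the space of real measures on $Z$ of total mass zero, normed by $\|\nu\|=\sup_{f\in S}|\nu(f)|$. In this norm $\Omega$ has diameter at most $2$, and $\|g\nu\|\le c^{\ell(g)}\|\nu\|$.

We regard $f\in V$ as an affine function on $\Omega$, with differential $df(\nu)=\nu(f)$. Note that $1\in V$, and that $\|df\|\le1$ if $f\in S\cap V$. Let $\mathcal P^k$ be the space of *polynomial $k$-forms* on $\Omega$, the complex span of the forms
$$f_1\cdots f_r\,df'_1\wedge\dots\wedge df'_k,\qquad f_i,f_i'\in V.$$
Put $\|\omega\|_\infty=\sup_{x\in\Omega}\|\omega(x)\|$, using the norm of Lemma 1.2.1. Then
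$$\|g\omega\|_\infty\le c^{k\ell(g)}\|\omega\|_\infty\qquad(\omega\in\mathcal P^k). \tag{4}$$
The map $g\mapsto g\omega$ is continuous, because $V$ is spanned by convolutions.

**1.2.3 Lemma.** *Let $n\ge2$ and assume $c^{2(n+1)}\le2$. There are operators $\kappa,\beta$ of degree $-1$ and $\Psi$ of degree $0$ on polynomial forms with the following properties.*

1. *$d\kappa+\kappa d=1-\mathrm{ev}$, where $\mathrm{ev}$ is evaluation at a point in degree $0$ and vanishes in other degrees. For $k\ge1$ and $\omega\in\mathcal P^k$ we have $\|\kappa\omega\|_\infty\le\frac2k\|\omega\|_\infty$.*
2. *$d\beta+\beta d=1-\Psi$. In degrees at most $n+1$ we have $\|\beta\omega\|_\infty\le\frac1n\|\omega\|_\infty$ and $\|\Psi\omega\|_\infty\le2\|\omega\|_\infty$.*
3. *On $\mathcal P^k$ with the norm $\max(\|\omega\|_\infty,\|d\omega\|_\infty)$, the operator $\Psi$ is a norm limit of bounded finite rank operators.*

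*Proof.* Let $\psi:\Omega\to\Omega$ be affine, with $f\circ\psi\in V$ for all $f\in V$. Put $\Phi_t=(1-t)\psi+t\,\mathrm{id}$, and let $\Phi_t'$ be its linear part. The usual homotopy operator
$$(I_\psi\omega)(x)=\int_0^1(\Phi_t')^*\,\iota_{x-\psi(x)}\,\omega(\Phi_t(x))\,dt$$
preserves polynomial forms and satisfies $dI_\psi+I_\psi d=1-\psi^*$.

For (1), take $\kappa=I_\psi$ with $\psi$ constant. Then $\Phi_t'=t\,\mathrm{id}$, and Lemma 1.2.1 gives the bound $2\int_0^1t^{k-1}dt$.

For (2), apply Lemma 1.2.2(2) with $\eta=1/(6n)$. Let $\Delta\subseteq\Omega$ be the simplex with vertices $\delta_{z_j}$. Define $\bar\pi:\Omega\to\Delta$ by $\bar\pi(x)=\sum x(\chi_j)\delta_{z_j}$. For $y\in\Delta$ put
$$\psi_y(x)=(1-\eta)\bar\pi(x)+\eta y.$$
Then $\|\psi_y(x)-x\|\le3\eta$, and the linear part of $\psi_y$ has norm at most $c^2$. Choose a smooth probability density $\rho$ supported in the interior of $\Delta$, and put
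$$\beta=\int I_{\psi_y}\,\rho(y)\,dy,\qquad\Psi=\int\psi_y^*\,\rho(y)\,dy.$$
Both operators preserve polynomial forms, and the estimates follow from Lemma 1.2.1.

For (3), note that $\Psi\omega=\bar\pi^*\bigl(J(\omega|_\Delta)\bigr)$. Here $J$ is the integral operator on $k$-forms on $\Delta$ with the smooth kernel
$$(1-\eta)^k\eta^{-\dim\Delta}\rho\bigl(\eta^{-1}(z-(1-\eta)x)\bigr),\qquad x,z\in\Delta.$$
Approximate this kernel by polynomials in the $C^1$ norm. The resulting operators have finite rank. They take values in $\mathcal P^k$ because $\chi_j\in V$. ∎

**1.2.4 Definition.** We recall the Mishchenko–Fomenko index in the form we need. Let $R$ be a unital Banach algebra, and consider bounded maps between Banach right $R$-modules. Call such a map *finite* if it factors through some $R^j$, and *compact* if it is a norm limit of finite maps. A map is *Fredholm* if it is invertible modulo compact maps. By a Neumann series it is then invertible modulo finite maps.

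Let $T:M\to M'$ be Fredholm, with parametrix $T'$. Write $1-TT'=ab$ with $a:R^j\to M'$. Then $(T,a):M\oplus R^j\to M'$ is split surjective. For $(x,r)$ in its kernel $E$ we have $x=(1-T'T)x-T'ar$. So the identity of $E$ is finite, and $E$ is finitely generated projective. Put
$$\operatorname{ind}T=[E]-[R^j]\in K_0(R).$$
Two choices $a,a'$ give the same index, by comparison with $(T,a,a')$. Maps close to a split surjection are split surjections with isomorphic kernels, so the index is locally constant. It is also constant along a continuous path of Fredholm maps $e_tM\to e'_tM'$, where $e_t,e'_t$ are continuous paths of idempotents, since nearby idempotents are conjugate.

**1.2.5 Lemma.** *For each $C\ge1$ there is $\delta>0$, independent of $n$, with the following property. Let $M=M^0\oplus\dots\oplus M^n$ be a Banach $R$-module with the maximum norm. Let $d,\beta,e$ be module maps of degrees $1,-1,0$ and of norm at most $C$. Assume that*
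$$d^2=0,\qquad e^2=e,\qquad 1-d\beta-\beta d\ \text{is compact},\qquad\|de-ed\|\le\delta.$$
*Put $a=ede$ and $b=e\beta e$. Then $T=a+bab:eM^{\rm even}\to eM^{\rm odd}$ is Fredholm.*

*Suppose also that $de=ed$, and that the complex $eM$ is the direct sum of a contractible complex and a finitely generated projective module $E$ in degree zero. Then $\operatorname{ind}T=[E]$.*

*Proof.* Work modulo compact maps. Write $\approx$ for equality up to an error of norm at most $\delta$ times a constant depending only on $C$.

We have $a\approx ed\approx de$. Hence $a^2\approx0$ and $ab+ba\approx e$, and so $ab^2\approx b^2a$. For $b'=bab$ this gives
$$ab'+b'a=(ab)^2+(ba)^2\approx ab+ba\approx e,\qquad (b')^2=b\,(ab^2)\,ab\approx b^3a^2b\approx0.$$
Thus $(a+b')^2\approx e$. For small $\delta$, the odd map $a+b'$ is therefore invertible modulo compact maps on $eM$. This proves the first statement.

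If $de=ed$, all these errors vanish. Consider the maps $b''$ of degree $-1$ on $eM$ with $ab''+b''a=e$ modulo compact maps. They form a convex set containing $b'$. For each of them, $(a+b'')^2=e+(b'')^2$ modulo compact maps, and this is invertible because $b''$ is nilpotent. So all the maps $a+b''$ have the same index.

Take $b''$ to be a contraction on the contractible summand and zero on $E$. Then $a+b''$ is invertible on the first summand and zero on $E$. Its index is $[E]$. ∎

**1.2.6 Theorem.** *For every $G$, every unconditional completion and every coefficient algebra $A$, the inclusion of the constant functions induces an injection*
$$K_0(\mathcal A(G,A))\longrightarrow K_0(\mathcal A(G,C(\Omega,A))).$$

*Proof.* Put $R=\mathcal A(G,A)^+$ and $R_\Omega=\mathcal A(G,C(\Omega,A))^+$. An element of the kernel has the form $[p_0]-[p_1]$, where $p_0,p_1\in M_m(R)$ are idempotents joined by a path of idempotents in $M_m(R_\Omega)$. We must show that $[p_0]=[p_1]$.

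We norm matrices by the largest row sum and $m$-tuples by the largest entry. For an element $x$ of a unital Banach algebra with $\|x^2-x\|<\frac14$, let
$$\Theta(x)=\tfrac12+(x-\tfrac12)\bigl(1+4(x^2-x)\bigr)^{-1/2}.$$
This is an idempotent, given by a convergent power series.

*Step 1: a polynomial path.* Consider the functions $\phi*f$ on $Z$ with $\|f\|_\infty\le1$, $\phi\ge0$ and $\int\phi=1$. By Stone–Weierstrass, the polynomials in these functions are dense in $C(\Omega)$. We can therefore approximate our path by a piecewise linear path
$$q_t=\lambda_t+\sum_{i=1}^r\phi_i\otimes\gamma_i\otimes a_{i,t}.$$
Here $\lambda_t\in M_m(\mathbb C)$, $\phi_i\in C_c(G)$, $a_{i,t}\in M_m(A)$, and the $\gamma_i$ are such polynomials. We arrange that $\|q_t^2-q_t\|\le\frac1{32}$ for all $t$. We also arrange that, for $j=0,1$, the element $q_j$ lies in $M_m(R)$ and $[\Theta(q_j)]=[p_j]$.

Let $S_0$ consist of the finitely many functions $\phi*f$ occurring in the $\gamma_i$, together with the corresponding $f$. Let $Y\subseteq G$ be a compact set containing the supports of all $\phi_i$ and $\phi_i*\phi_l$.

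Let $n\ge2$ be an integer, to be fixed in Step 4. Choose $c>1$ so that $c^{2(n+1)}\le2$ and $c^{(n+1)\ell(s)}\le2$ for $s\in Y$. Apply Lemmas 1.2.2 and 1.2.3 to these data.

Below, $C$ denotes constants *independent of $n$ and $t$*. The variables of the $\gamma_i$ lie in $S\cap V$, so $\gamma_i\in\mathcal P^0$ and $\|d\gamma_i\|_\infty\le C$.

*Step 2: the modules.* For $\omega\in\mathcal P^k$ put $|\omega|=n^{-k}\|\omega\|_\infty$. Let $\mathcal E^k$ be the completion of $\mathcal P^k$ in the norm $\max(|\omega|,|d\omega|)$. Let $\mathcal E^k(A)$ be its completed injective tensor product with $A$. On the latter define seminorms
$$|u|_g=\sup\{|(1\otimes\zeta)u| : \zeta\in A^*\text{ has norm at most }1\text{ with respect to }\|\cdot\|_g\}.$$
For $u\in C_c(G,\mathcal E^k(A))$ put
$$|u|=\inf\{\|\phi\|_{\mathcal A}:\phi\in C_c(G),\ |u(g)|_g\le\phi(g)\text{ for all }g\}.$$
On $\mathcal E^k\oplus C_c(G,\mathcal E^k(A))$ put $|\omega+u|=|\omega|+|u|$. Let $\tilde M^k$ be the sum of $m$ copies of the completion of this space in the norm
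$$\|x\|=\max(|x|,|dx|).$$
It is a Banach right $R$-module under
$$(\omega b)(g)=\omega\otimes b(g),\qquad(ub)(g)=\int u(s)\,\alpha_s(b(s^{-1}g))\,ds,$$
where $A$ acts on the second tensor factor.

A bounded operator $T$ between the spaces $\mathcal E^k$ acts on these modules pointwise, as $T\otimes1$. This is a module map of norm at most $2\|T\|$. An estimate $|T\omega|\le C'|\omega|$ passes to the modules with the same constant. A rank one operator gives a map which factors through $R^m$.

The homotopy formulas show that $\kappa$ and $\beta$ are bounded on the spaces $\mathcal E^k$ where we use them. Lemma 1.2.3 now shows that $\Psi$ is compact, and that
$$|\beta x|\le|x|,\quad|\Psi x|\le2|x|\quad(\deg x\le n),\qquad|\kappa x|\le2|x|\quad(\deg x=n+1). \tag{5}$$
The estimate for $\beta$ also holds on the elements $dx$ with $\deg x=n$.

Put $M^k=\tilde M^k$ for $k<n$, and let $M^n$ be the kernel of $d$ in $\tilde M^n$. The map $d\kappa$ is a bounded projection onto $M^n$, so $\Psi$ is still compact on $M=\bigoplus_{k\le n}M^k$. On $M$ we have $\|d\|\le1$. From $d\beta=1-\beta d-\Psi$ and (5) we get $\|\beta\|\le4$.

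*Step 3: the action of the path.* Fix $t$ and write $q_t=\lambda+q$, where $\lambda$ is the scalar part. Let $G$ act diagonally on $\mathcal E^k(A)$. Define a module map $L$ on $\tilde M^k$ by
$$(Lu)(g)=\lambda u(g)+\int q(s)\cdot s\bigl(u(s^{-1}g)\bigr)\,ds,\qquad L\omega=\lambda\omega+\bigl(g\mapsto q(g)\cdot g\omega\bigr).$$
Define $L':\tilde M^k\to\tilde M^{k+1}$ by the same formulas, omitting $\lambda$ and replacing multiplication by $q(s)$ with wedging by $dq(s)$. The Leibniz rule gives
$$dL=Ld+L',\qquad dL'=-L'd. \tag{6}$$

We claim that in degrees $k\le n$,
$$|Lx|\le C|x|,\qquad|(L^2-L)x|\le\tfrac1{16}|x|,\qquad|L'x|\le Cn^{-1/2}|x|. \tag{7}$$
Let $f\in C(\Omega,A)$ and $s\in Y$. By (4) and Definition 1.1.2, applied at each point of $\Omega$,
$$|f\cdot su|_{sg}\le2\|f\|_s\,|u|_g.$$
Integrating over $s$ and using unconditionality gives the first inequality in (7). The operator $L^2-L$ is given by the formula for $L$, with $q_t^2-q_t$ in place of $q_t$. So the same argument gives the second inequality.

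For the third, use $dq(s)=\sum\phi_i(s)\,d\gamma_i\otimes a_{i,t}$. Lemma 1.2.1 and the scaling in $|\cdot|$ give
$$|d\gamma_i\wedge\omega|\le\frac{3\sqrt{n+1}}{n}\,\|d\gamma_i\|_\infty\,|\omega|\le Cn^{-1/2}|\omega|.$$
Summing over $i$ and integrating as before proves the claim.

Now define $Q=Q_t$ on $M$ by
$$Q=L\ \text{ on }M^k\ (k<n),\qquad Q=d\kappa L=L-\kappa L'\ \text{ on }M^n.$$
The last equality holds because $dLx=L'x$ when $dx=0$. We obtain
$$\|Q\|\le C,\qquad\|Q^2-Q\|\le\tfrac1{16}+Cn^{-1/2},\qquad\|dQ-Qd\|\le Cn^{-1/2}. \tag{8}$$

To verify (8) in degrees below $n$, combine (7) with (6) and its consequence
$$d(L^2-L)=(L^2-L)d+L'L+LL'-L'.$$
On $M^n$ the norm is $|\cdot|$, and $|(Q-L)x|\le Cn^{-1/2}|x|$ by (5) and (7). This gives the first two estimates there. Finally, $dQ-Qd$ equals $L'$ in degrees below $n-1$, and equals $L'+\kappa L'd$ in degree $n-1$. Both have norm at most $Cn^{-1/2}$, by (5), (6) and (7).

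*Step 4: the index.* For large $n$ we have $\|Q_t^2-Q_t\|\le\frac18$, so $e_t=\Theta(Q_t)$ is a norm continuous path of idempotents on $M$. The power series for $\Theta$ and (8) give
$$\|e_t\|\le C,\qquad\|de_t-e_td\|\le Cn^{-1/2}.$$
Fix $n$ so large that Lemma 1.2.5 applies. It gives a continuous path of Fredholm maps $T_t$, and therefore $\operatorname{ind}T_0=\operatorname{ind}T_1$.

Let $j\in\{0,1\}$. Since $q_j$ is constant on $\Omega$, we have $L'=0$, so $e=e_j$ commutes with $d$. The constant functions form a copy of $R^m$ in $M^0$, on which $Q_j$ is left multiplication by $q_j$. Hence $e$ acts there as $\Theta(q_j)$.

It follows that $\Pi=e\,\mathrm{ev}\,e$ is an idempotent chain map with range $\Theta(q_j)R^m$. Moreover
$$d(e\kappa e)+(e\kappa e)d=e-\Pi,$$
so the complex $(e-\Pi)M$ is contractible. Lemma 1.2.5 gives $\operatorname{ind}T_j=[\Theta(q_j)]=[p_j]$. Thus $[p_0]=[p_1]$. ∎

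### §1.3 The Assembly Map is an Isomorphism

The first lemma collects known results, and is the only place where a coarse embedding is used.

**1.3.1 Lemma.** *If $G$ embeds coarsely into Hilbert space, there is a nonempty compact metrizable $G$-space $Z$ such that $N\otimes C(\Omega)$ is zero in $KK^G$.*

*Proof.* By [STY] for discrete groups and [DL] in general, there is a compact $G$-space $Z$ such that the groupoid $Z\rtimes G$ has a continuous proper conditionally negative type function $\psi$. The functions $\psi(\cdot,g)$ and their translates generate a separable subalgebra of $C(Z)$, so we may take $Z$ metrizable. Integrating $\psi(\cdot,g)$ against probability measures gives a function of the same kind on $\Omega\rtimes G$.

Tu's theorem [Tu, Proposition 3.8 and Théorème 9.3] states that, for such a groupoid, $C(\Omega)$ is a retract of a proper algebra in $KK^{\Omega\rtimes G}$. Since $\Omega$ is compact, this algebra is also a proper $G$-C\*-algebra. Now apply 1.1.4(3). ∎

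**1.3.2 Proposition.** *Let $\varphi:G\to\Gamma$ be a continuous homomorphism to a second countable locally compact group which embeds coarsely into Hilbert space. Let $N_\Gamma$ be the algebra of 1.1.4(2) for $\Gamma$. Then $F_*(\varphi^*N_\Gamma\otimes D)=0$ for every $G$-C\*-algebra $D$, every unconditional completion and every coefficient algebra $A$.*

*Proof.* Choose $\Omega$ for $\Gamma$ as in Lemma 1.3.1, and let $G$ act on it through $\varphi$. Put $D'=\varphi^*N_\Gamma\otimes D$. The inclusion of the constants factors through morphisms of coefficient algebras
$$D'\hat\otimes A\longrightarrow\bigl(C(\Omega)\otimes D'\bigr)\hat\otimes A\longrightarrow C(\Omega,D'\hat\otimes A).$$
The crossed product of the middle algebra has zero K-theory, by Lemmas 1.3.1 and 1.1.5. The composite is injective on $K_0$ of the crossed products, by Theorem 1.2.6. So $F_0(D')=0$. Replacing $D$ by $\Sigma D$ gives $F_1(D')=0$. ∎

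Taking $\varphi=\mathrm{id}$ and $D=\mathbb C$ proves the first part of the Main Theorem.

**1.3.3 Theorem.** *If $G$ embeds coarsely into Hilbert space, then the assembly map $F_*(P)\to K_*(\mathcal A(G,A))$ is an isomorphism for every unconditional completion and every coefficient algebra.* ∎

In the next two corollaries, $G$ embeds coarsely into Hilbert space.

**1.3.4 Corollary.** *Suppose that a morphism $A\to A'$ induces isomorphisms on $K_*^H$ for all compact subgroups $H$. Then it induces an isomorphism $K_*(\mathcal A(G,A))\to K_*(\mathcal A(G,A'))$. Moreover, $K_*(\mathcal A(G,A))$ depends neither on the unconditional completion nor on the norms $\|\cdot\|_g$.*

*Proof.* The morphism gives a natural transformation between two functors as in Lemma 1.1.5. It is an isomorphism on each $C_0(G/H)$ by Lemma 1.1.7, hence on $P$ by 1.1.4(2), hence on $\mathbb C$ by Theorem 1.3.3.

To compare two completions, or two families of norms, apply the same argument to the maps from the crossed product defined by their maximum. ∎

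**1.3.5 Corollary (Bost conjecture).** *For every $G$-C\*-algebra $D$, Lafforgue's assembly map*
$$\mu_{\mathcal A}:K^{\rm top}_*(G;D)\to K_*(\mathcal A(G,D))$$
*is an isomorphism.*

*Proof.* Take $A=\mathbb C$, so that the right side is $F_*(D)$. The map $\mu_{\mathcal A}$ is a natural transformation of homological functors which preserve countable sums. It is an isomorphism for proper $D$ [La2, §1.7], hence for $P\otimes D$ by 1.1.4(3). Both functors vanish on $N\otimes D$, by 1.1.4(3) and Proposition 1.3.2. The Five Lemma finishes the proof. ∎

**1.3.6 Corollary (Thom isomorphism).** *Let $G$ be a connected Lie group with maximal compact subgroup $H$, and let $r=\dim G/H$. Assume that the representation of $H$ on $\mathfrak g/\mathfrak h$ lifts to $\mathrm{Spin}(r)$. Then*
$$K_*(\mathcal A(G,A))\cong K^H_{*+r}(A).$$

*Proof.* Connected Lie groups are amenable at infinity [AD], and so embed coarsely into Hilbert space [DL]. The class of the Dirac operator on $G/H$ becomes invertible over every compact subgroup, by equivariant Bott periodicity [Ka]. So we may take $P=\Sigma^rC_0(G/H)$. Apply Theorem 1.3.3 and Lemma 1.1.7. ∎

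### §1.4 Replacing Banach Algebras with Fréchet Algebras

We write $RK_*$ for Phillips's representable K-theory [Ph]. It agrees with $K_*$ on Banach algebras and has six term exact sequences [Ph, Corollary 7.8, Theorem 6.1]. For an inverse limit of Banach algebras along maps with dense range, it has a Milnor $\varprojlim^1$ sequence [Ph, Theorem 6.5].

**1.4.1 Definition** [Sc]. Let $\sigma$ be a weight. An action on a Fréchet algebra $A$ is *$m$-$\sigma$-tempered* if the topology of $A$ is given by increasing submultiplicative seminorms with
$$\|\alpha_g(a)\|_j\le C_j\,\sigma(g)^{d_j}\|a\|_j.$$
Let $L_1^\sigma(G,A)$ be the completion of $C_c(G,A)$ in the seminorms $\int\sigma(g)^k\|f(g)\|_j\,dg$, for $j,k\in\mathbb N$. If $G$ is a Lie group, let $\mathcal S^\sigma(G,A)$ be its subalgebra of smooth vectors for right translation.

For $G=\mathbb R$ and $\sigma(t)=1+|t|$, these are the actions and the smooth crossed product of [PS].

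**1.4.2 Theorem.** *Let $G$ embed coarsely into Hilbert space, let $\sigma$ be any weight, and let $A$ be a Fréchet algebra with an $m$-$\sigma$-tempered action. Then $D\mapsto RK_*(L_1^\sigma(G,D\hat\otimes A))$ is a homological functor on $KK^G$, and the assembly map*
$$RK_*(L_1^\sigma(G,P\hat\otimes A))\longrightarrow RK_*(L_1^\sigma(G,A))$$
*is an isomorphism.*

*Proof.* Let $A_j$ be the Banach algebra determined by $\|\cdot\|_j$. We may assume $C_j\ge1$ and $d_j\ge0$. Put $v_j=C_j\sigma^{d_j}$, $u_1=1$ and $u_{j+1}=\sigma u_jv_j$. Make $A_j$ a coefficient algebra by applying Example 1.1.3 to $u_j$ and $v_j$. By (2),
$$L_1^\sigma(G,D\hat\otimes A)=\varprojlim L^1(G,D\hat\otimes A_j),$$
and the connecting maps have dense range.

By the Milnor sequence, a homomorphism which is a K-theory isomorphism at every level is one in the limit. So the functor is homotopy invariant and stable, by Lemma 1.1.5. Linearly split extensions give extensions of Fréchet algebras, so it is split exact and homological as before. It vanishes on $N$, by Theorem 1.3.3 and the Milnor sequence. ∎

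**1.4.3 Corollary.** *Let $G$ be a contractible Lie group, and let $\sigma$ and $A$ be as in Theorem 1.4.2. Then*
$$RK_*(\mathcal S^\sigma(G,A))\cong RK_*(L_1^\sigma(G,A))\cong RK_{*+\dim G}(A).$$

*Proof.* Here $P=\Sigma^{\dim G}C_0(G)$. The second isomorphism follows from Theorem 1.4.2 and the Milnor sequence, applied to the homomorphisms (3).

Right translation commutes with left convolution. So its $C^j$ vectors form a dense left ideal in $L^1(G,A_j)$, which is a Banach algebra in its own norm. A left ideal is spectrally invariant. These ideals have inverse limit $\mathcal S^\sigma(G,A)$, and the Milnor sequence gives the first isomorphism, as in [PS, Lemma 1.1.9]. ∎

## §2 Crossed Products by Discrete Groups

In this section all groups are countable and discrete. We show that the Main Theorem extends to many groups which do not embed coarsely into Hilbert space.

**2.1 Definition.** Let $\mathcal B$ be the class of groups whose assembly map is an isomorphism for all unconditional completions and all coefficient algebras.

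**2.2 Lemma.**

1. *For any subgroup $H\subseteq G$, we have $F_*(c_0(G/H))\cong K_*(\mathcal A(H,A))$, where $\mathcal A(H)$ has the restricted norm.*
2. *If $G\in\mathcal B$ and $D$ is zero in $KK^H$ for all finite subgroups $H$, then $F_*(D)=0$.*

*Proof.* (1) Compress the crossed product by the characteristic function of $\{x_1H,\dots,x_rH\}$. The $(i,l)$ corner consists of the $A$-valued functions $f$ supported on $x_iHx_l^{-1}$. Sending $f$ to $s\mapsto\alpha_{x_i}^{-1}(f(x_isx_l^{-1}))$ identifies the compression with $M_r(\mathcal A(H,A))$, up to equivalence of norms. These compressions have dense union.

(2) Consider the functor of Lemma 1.1.5 for the coefficient algebra $D\hat\otimes A$. It vanishes on $c_0(G/H)$ for finite $H$, by (1) and Lemma 1.1.5 for $H$. So it vanishes on $P$, and hence on $\mathbb C$. ∎

By part (2), the proof of Corollary 1.3.5 works for every $G\in\mathcal B$.

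**2.3 Theorem.**

1. *Let $\varphi:G\to\Gamma$ be surjective, with $\Gamma$ coarsely embeddable into Hilbert space. If $\varphi^{-1}(H)\in\mathcal B$ for every finite subgroup $H\subseteq\Gamma$, then $G\in\mathcal B$.*
2. *The class $\mathcal B$ is closed under colimits of sequences, with arbitrary connecting maps.*

*Proof.* Put $A'=N\hat\otimes A$, where $N$ is taken for $G$. We must show that $K_*(\mathcal A(G,A'))=0$.

(1) Consider the functor $D\mapsto K_*(\mathcal A(G,\varphi^*D\hat\otimes A'))$ on $KK^\Gamma$. It vanishes on $N_\Gamma$ by Proposition 1.3.2. For finite $H$, its value on $c_0(\Gamma/H)$ is $K_*(\mathcal A(\varphi^{-1}(H),A'))$, which is zero by Lemma 2.2. So it vanishes on $P_\Gamma$ as well, and therefore on $\mathbb C$.

(2) We follow the argument of [BEL]. Let $G=\varinjlim G_i$, with maps $\varphi_i:G_i\to G$. Give $C_c(G_i)$ the unconditional norm $\phi\mapsto\|(\varphi_i)_*|\phi|\,\|_{\mathcal A}$, and pull $A'$ back to $G_i$. A finitely supported function on $G_i$ eventually has the same norm as its image on $G$. So $\mathcal A(G,A')$ is the Banach algebra direct limit of the $\mathcal A(G_i,A')$. Each of these has zero K-theory by Lemma 2.2(2), applied to $\varphi_i^*N$. ∎

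**2.4 Corollary (Pimsner–Voiculescu sequence).** *Let $\sigma$ be any weight on $\mathbb Z$, and let $\alpha$ generate an $m$-$\sigma$-tempered action on a Fréchet algebra $A$. There is a six term exact sequence*
$$\cdots\to RK_i(A)\xrightarrow{\ \mathrm{id}-\alpha_*^{-1}\ }RK_i(A)\to RK_i(L_1^\sigma(\mathbb Z,A))\to RK_{i-1}(A)\to\cdots.$$

*Proof.* We may take $P=\Sigma C_0(\mathbb R)$, and $C_0(\mathbb R)$ is the mapping torus of the shift on $c_0(\mathbb Z)$. Apply the functor of Theorem 1.4.2 to the mapping torus extension. By the proof of Lemma 2.2(1) and the Milnor sequence, the functor sends $c_0(\mathbb Z)$ to $RK_*(A)$ and the shift to $\alpha_*^{-1}$. ∎

## §3 Examples and Applications

**3.1 Example.** Every countable exact group embeds coarsely into Hilbert space, and so belongs to $\mathcal B$. This covers all countable linear groups over any field [GHW], mapping class groups of surfaces of finite type [Ha, Ki], and $\mathrm{Out}(F_n)$ [BGH]. For each of them, Corollary 1.3.5 gives
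$$K_*^{\rm top}(G)\cong K_*(\ell^1(G)).$$
By Theorem 2.3, the same holds for every extension of one countable coarsely embeddable group by another, although such an extension need not be coarsely embeddable [AT]. It also holds for all colimits of sequences of these groups.

**3.2 Example.** Let $G\in\mathcal B$ have property RD with respect to a length function $\ell$. For large $s$, the space $H^s(G)=\ell^2(G,(1+\ell)^{2s})$ is an unconditional completion, after rescaling its norm. The inclusion $H^s(G)\to C^*_r(G)$ is an isomorphism on K-theory [La1]. Its composite with $\mu_{H^s}$ is the Baum–Connes assembly map [La2]. Therefore:

*Every group in $\mathcal B$ with property RD satisfies the Baum–Connes conjecture with trivial coefficients.*

Mapping class groups have property RD [BM]. Both RD and coarse embeddability pass to subgroups. So *mapping class groups of surfaces of finite type, and all their subgroups, satisfy the Baum–Connes conjecture.* In particular, the reduced C\*-algebra of a torsion-free subgroup of a mapping class group has no nontrivial idempotents.

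**3.3 Example.** Let $\mathbb R$ act on $A=C^\infty(X)$ by a smooth flow on a closed manifold $X$. If the derivative of the flow grows exponentially, as it does for an Anosov flow, the action is not $m$-tempered in the sense of [PS]. It is always $m$-$\sigma$-tempered for $\sigma(t)=e^{|t|}$. Corollary 1.4.3 gives
$$RK_*(\mathcal S^\sigma(\mathbb R,C^\infty(X)))\cong K^{*+1}(X).$$
The corollary applies in the same way to smooth actions on $X$ of any simply connected solvable Lie group, or of the universal cover of $SL_2(\mathbb R)$, with $\sigma$ the exponential of a left invariant Riemannian length.

**3.4 Remark.** We do not know whether $\mathcal B$ contains every countable group. Theorem 1.2.6 holds for all groups, so the missing step is the vanishing over $\Omega$ which Lemma 1.3.1 supplies. The function used there exists only when $G$ embeds coarsely into Hilbert space [DL].

The proof also gives no direct information about reduced crossed products, since the spaces $\mathcal E^k$ are not Hilbert spaces. For instance, it does not settle the Baum–Connes conjecture for $SL_3(\mathbb Z)$, which lacks property RD. Counterexamples to that conjecture for general groups have recently been announced [OA]; they concern $C^*_r(G)$ rather than unconditional completions.
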